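\documentclass[a4paper]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{An $n(\log n)^{1+o(1)}$ bound for the complexity of Euler's constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Binary splitting gives $n$ bits of Euler's constant in time
$O(M(n)\log^2 n)$, where $M(n)$ is the cost of multiplying $n$-bit integers.
For several decades this bound has improved only through faster
multiplication. We reduce it to $O(M(n)\log n\log\log n)$ on a multitape
Turing machine, and to $O(n\log n\,(\log\log n)^3)$ bit operations if the
machine has random access at logarithmic cost. We obtain the same bounds for
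$\zeta(3),\zeta(5),\ldots$, Catalan's constant, the gamma function at rational
points, and geometrically convergent hypergeometric series with rational
parameters and argument.
\end{abstract}

\section{Introduction}

The methods of Sweeney \cite{Sweeney} and of Brent and McMillan \cite{BM}
obtain Euler's constant
\[
\gamma=\lim_{k\to\infty}(H_k-\ln k),\qquad H_k=1+\frac12+\cdots+\frac1k,
\]
from Taylor series of entire functions at a large argument. To get $n$ bits,
by which we mean an approximation with error at most $2^{-n}$, one takes
$O(n)$ terms. Summing them by binary splitting costs
\begin{equation}\label{eq:old}
O(M(n)\log^2 n),
\end{equation}
where $M(n)$ bounds the time to multiply $n$-bit integers \cite{BB,BZ,HP}.
The same bound holds for constants such as $\zeta(3)$ and Catalan's constant,
which are approximated by sums of the form
\begin{equation}\label{eq:hyp}
\sum_{k=0}^{T-1}
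\frac{(\alpha_1)_k\cdots(\alpha_d)_k}{(\beta_1)_k\cdots(\beta_d)_k}\,z^k,
\qquad (\alpha)_k=\alpha(\alpha+1)\cdots(\alpha+k-1),
\end{equation}
with rational $\alpha_i,\beta_i,z$ and $T=O(n)$.

For $\pi$ and $\ln2$, the arithmetic-geometric mean saves a factor $\log n$
\cite{Brent}. No such iteration is known for $\gamma$, $\zeta(3)$ or Catalan's
constant. Cheng, Gergel, Kim and Zima \cite{CGKZ} and Cheng, Hanrot, Thom\'e,
Zima and Zimmermann \cite{CHTZZ} instead used the fact that \eqref{eq:hyp} has
only $O(T)$ bits in lowest terms, the former with modular arithmetic and the
latter with factored integers. They saved space but did not improve
\eqref{eq:old}, because the cancellation occurs only near the root of the
splitting tree \cite[\S5.2]{CHTZZ}. To our knowledge, \eqref{eq:old} is still
the best published bound for these constants; see \cite[\S2.2]{Johansson} for
a recent account.

Here we improve \eqref{eq:old} in two models. The first is the multitape
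Turing machine. We assume that $M(n)/n$ is nondecreasing, that
$M(n^2)/n^2=O(M(n)/n)$, and that $M(n)=O(n\log n)$, as is allowed by
\cite{HvdH}. Division and roots of fixed order then cost $O(M(n))$
\cite[\S4.2]{BZ}. The second model, which we call \emph{random access}, is the
same machine with one more instruction: a head can jump to a cell whose address
has been written in binary, at a cost equal to the length of the address.
Neither model has unit-cost operations on words. With
\begin{equation}\label{eq:mu}
\mu(n)=\begin{cases}
M(n)/n&\text{on a multitape Turing machine},\\
(\log\log n)^2&\text{with random access},
\end{cases}
\end{equation}
our bound in both cases is
\begin{equation}\label{eq:new}
O(n\,\mu(n)\log n\log\log n).
\end{equation}
All the algorithms are deterministic, and all precomputation is counted.

Section~\ref{sec:trees} shows that each level of a product or remainder tree
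costs $O(\mu(n))$ per bit. This is standard on a multitape machine. With random
access, we achieve it by storing integers in a form that is close to their
Fourier transform and still permits carrying.

Section~\ref{sec:sums} reduces the number of bits per level for \eqref{eq:hyp}
from $O(T\log T)$ to $O(T\log\log T)$. We cut the sum into about $\log^3T$
blocks. Once a common factor is removed, each block is determined by its
residues modulo primes much smaller than $T$. Modulo such a prime the term
ratio is periodic, so all the blocks can be moved into one short range of
indices (Lemma~\ref{lem:sum}).

This does not apply to the usual series for $\gamma$, whose terms have
factorials in the denominator with nothing to cancel them.
Section~\ref{sec:error} therefore bounds the error in a different
approximation, obtained by numerical differentiation of a quotient of gamma
functions.

Theorem~\ref{thm:main} in Section~\ref{sec:complete} combines these results to
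prove \eqref{eq:new} for $\gamma$. Corollary~\ref{cor:others} treats the other
constants.

\section{Bounds for product and remainder trees}\label{sec:trees}

Lemmas~\ref{lem:rot}--\ref{lem:code} concern the random access model. Let $n$
be large, let $b$ be the least power of two with $b\ge8\log_2n$, and put
$B=2^b$. The lengths $m$ and $r$ below are powers of two of size $O(n)$. We
write $\|\cdot\|$ for the Euclidean norm of a vector, or of the coefficient
vector of a polynomial, and $[x^k]f$ for the coefficient of $x^k$ in $f$.

Complex numbers are kept in fixed point with $O(b)$ bits. An arithmetic
operation or a table access costs $O(b\log b)$. A cyclic convolution of length
$r$ costs $O(M(rb))$, by packing the vectors into integers. To \emph{apply} a
matrix means to compute the image of a vector of norm $B^{O(1)}$ with error at
most $B^{-c}$, for any prescribed constant $c$. We only compose a bounded
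number of maps of norm $B^{O(1)}$, or $O(\log n)$ unitary maps, so $O(b)$ guard
bits cover the rounding errors.

Let $\omega=e^{2\pi i/r}$, and let $\theta/\pi\in[-1,1]$ be a rational number
with $O(b)$ bits. We denote by $V_{r,\theta}$ the unitary matrix such that
\[
V_{r,\theta}\,\bigl(g(\omega^k)\bigr)_{0\le k<r}
=\bigl(g(e^{i\theta/r}\omega^k)\bigr)_{0\le k<r}
\]
for all polynomials $g$ of degree less than $r$. Its inverse is
$V_{r,-\theta}$. Edelman, McCorquodale and Toledo \cite{EMT}, following Dutt
and Rokhlin, apply such matrices by the fast multipole method and use them to
factor the Fourier transform. We need a bound in bit operations, which we prove
directly.

\begin{lemma}\label{lem:rot}
After a precomputation costing $O(rb\log b\log n)+b^{O(1)}$, the matrix
$V_{r,\theta}$ can be applied in time $O(rb\log b)$.
\end{lemma}
\begin{proof}
For a function $u$ on $\Z/r\Z$, write $\widehat u(k)=\sum_ju(j)\omega^{jk}$.
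We identify a function of period $1$ with its values at the points $j/r$.
Given $\widehat u$, we must find $\widehat{\sigma u}$, where
$\sigma(t)=e^{i\theta t}$ for $0\le t<1$. This is a cyclic convolution with a
vector that can be precomputed, which settles the case $r\le b^5$.

Suppose that $r>b^5$, and put $w=b^4$. Multiplying $u$ by a trigonometric
polynomial $\sum_{|l|\le w}c_le^{2\pi ilt}$ replaces $\widehat u(k)$ by
$\sum_lc_l\widehat u(k+l)$. If $\widehat u$ is cut into pieces of length $w$,
this costs
\begin{equation}\label{eq:band}
O((r/w)M(wb))=O(rb\log b).
\end{equation}
The function $\rho(t)=4^w\binom{2w}{w}^{-1}\cos^{2w}(\pi t)$ is such a
polynomial. It is nonnegative with mean $1$. Since $\cos y\le e^{-y^2/2}$ on
$[0,\pi/2]$, we have
\[
\rho(t)\le\eta:=(2w+1)e^{-\pi^2b^2}\qquad(1/b\le|t|\le1/2).
\]
For large $n$, the number $\eta$ is smaller than any fixed power of $1/B$.

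Let $c=\int_{-1/2}^{1/2}\rho(\tau)e^{-i\theta\tau}d\tau$, so that
$|c-1|\le\pi/b+2\eta\le1/2$. Let $P$ be the periodic convolution of $\rho/c$
with $\sigma$. If $1/b\le t\le1-1/b$, then
$\sigma(t-\tau)=\sigma(t)e^{-i\theta\tau}$ for $|\tau|<1/b$, and hence
$|P(t)-\sigma(t)|\le4\eta$. Let $I\subset\Z/r\Z$ consist of the classes of the
integers $j$ with $|j|<r/b$. Let $\nu$ equal $\sigma-P$ on $I$ and zero
elsewhere. Then $|\nu|\le3$ and
\begin{equation}\label{eq:split}
\|\sigma u-Pu-\nu u\|\le4\eta\|u\|.
\end{equation}
We find $\widehat{Pu}$ by \eqref{eq:band}, so only $\widehat{\nu u}$ is still
needed.

Let $Q$ be the periodic convolution of $\rho$ with the indicator function of
$[-2/b,2/b]$. Then $0\le Q\le1$, with $Q(t)\ge1-\eta$ for $|t|\le1/b$ and
$Q(t)\le\eta$ for $3/b\le|t|\le1/2$. Put $r'=4r/b$. The set $I$ embeds in
$\Z/r'\Z$, so $\nu$ defines a function $\nu'$ on this group, supported on the
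image of $I$. We compute the transforms of the following five functions in turn.
\begin{enumerate}
\item $u_1=Qu$, by \eqref{eq:band}.
\item The function $u_2$ on $\Z/r'\Z$ obtained by summing $u_1$ over each
residue class modulo $r'$. Its transform of length $r'$ is
$\widehat u_2(k)=\widehat u_1(kr/r')$.
\item $u_3=\nu'u_2$. This needs a convolution of length $r'$, which costs
$O(M(r'b))=O(r\log r)=O(rb)$.
\item The periodic extension $u_4$ of $u_3$ to $\Z/r\Z$. We have
$\widehat u_4(kr/r')=(r/r')\widehat u_3(k)$, and the other values of
$\widehat u_4$ are zero.
\item $u_5=Qu_4$, by \eqref{eq:band}.
\end{enumerate}
If $j\in I$, then $Q\ge1-\eta$ at $j$, while $Q\le\eta$ at all other elements
of $\Z/r\Z$ congruent to $j$ modulo $r'$. Thus
$|u_2(j)-u(j)|\le b\eta\|u\|$ for $j\in I$, and every value of $u_5-\nu u$ is
$O(b\eta\|u\|)$. With \eqref{eq:split}, this shows that
$\widehat{Pu}+\widehat u_5$ is a sufficiently accurate result.

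The coefficients of $P$ and $Q$ are given by binomial coefficients and
integrals of exponentials, and cost $b^{O(1)}$. The values of $\sigma$ are
successive powers of one number. One ordinary FFT gives the values of $P$, and
another gives the transform of $\nu'$.
\end{proof}

Let $Z_m$ be the set of roots of $x^m+1$, in the order $e^{(2k+1)\pi i/m}$,
$0\le k<m$. Let $F_m$ map a polynomial of degree less than $m$ to its values on
$Z_m$, so that $F_m/\sqrt m$ is unitary. The next lemma combines
Lemma~\ref{lem:rot} with Nussbaumer's polynomial transforms \cite{Nussbaumer}.
Resampling and polynomial transforms are also used together in \cite{HvdH}.

\begin{lemma}\label{lem:factor}
There is a unitary matrix $U_m$ such that $E_m=U_mF_m$ has integer entries.
After a precomputation costing $O(n\log^2n\log\log n)$, which serves for all
$m$, both $U_m$ and $U_m^{-1}$ can be applied in time $O(mb\,\mu(n))$.
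\end{lemma}
\begin{proof}
Take $U_1=E_1=(1)$. For $m\ge2$, write $m=rs$ with $r=s$ or $r=2s$. Any $f$ of
degree less than $m$ can be written uniquely as $f(x)=g(x,x^r)$, where $g(x,y)$
has degree less than $r$ in $x$ and less than $s$ in $y$. Put
\[
f_a(y)=g(y^{2sa/r},y)\bmod(y^s+1),\qquad0\le a<r.
\]
The map $f\mapsto(f_a)_a$ has integer coefficients. By induction, so does the
map defined by $E_mf=(E_sf_a)_a$.

Let $\xi=e^{i\theta}\in Z_s$, with $|\theta|\le\pi$. The points $\zeta\in Z_m$
with $\zeta^r=\xi$ are the $e^{i\theta/r}\omega^k$, and at these points
$f(\zeta)=g(\zeta,\xi)$. Applying $V_{r,-\theta}$ to these $r$ values gives the
numbers $g(\omega^k,\xi)$. Since $\xi$ has order $2s$, the number $\xi^{2s/r}$
has order $r$. Hence the $g(\omega^k,\xi)$ are the $f_a(\xi)$ in another order.
Doing this for each $\xi$ gives all the vectors $F_sf_a$, and we finish by
applying $U_s$ to each of them.

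Every step is unitary, and we define $U_m$ to be their composition. The
recursion has depth $O(\log\log n)$. At each depth, the rotations cost
$O(mb\log b)$ in total by Lemma~\ref{lem:rot}. So do the permutations, which
take one address calculation and $O(1)$ jumps per entry. Reversing the steps
applies $U_m^{-1}$. For each $m$ we prepare $2s\le2\sqrt m$ rotations of length
$r$, and summing over the powers of two $m=O(n)$ bounds the precomputation.
\end{proof}

It is well known that transforms can be reused between multiplications; see for
example \cite{vdHJ}. The obstacle to doing so throughout a tree is the growth
of the coefficients. We control it using the identities
\begin{equation}\label{eq:orth}
E_m^{\mathsf T}E_m=E_mE_m^{\mathsf T}=mI,
\end{equation}
which hold because $E_m/\sqrt m$ is real and unitary.

\begin{lemma}\label{lem:code}
After a precomputation costing $O(n\log^2n\log\log n)$, the integers $a$ with
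$|a|\le B^m/8$ can be represented by \emph{codes of length $m$}, each occupying
$O(mb)$ bits. The following operations on codes cost $O(mb\,\mu(n))$, provided
that the result is in range:
\begin{enumerate}
\item[(i)] forming a sum, a difference, a product or a power of two;
\item[(ii)] doubling or halving the length;
\item[(iii)] given $1\le k\le mb$, forming an integer $a'$ with
$|a'-a/2^k|<1$.
\end{enumerate}
Conversion to or from binary costs $O(mb\log b\log n)$.
\end{lemma}
\begin{proof}
We store $f\in\Z[x]$, with $\deg f<m$ and $\|f\|\le B^3$, as the exact integer
vector $E_mf$. By Lemma~\ref{lem:factor} we can pass to an approximation of
$F_mf$, and we can return by applying $U_m$ and rounding. With a table of roots
of unity, we can therefore form monomials, add, and multiply modulo $x^m+1$ in
time $O(mb\,\mu(n))$. In the same time we can find any one coefficient, from
$[x^k]f=m^{-1}\sum_{\zeta\in Z_m}f(\zeta)\zeta^{-k}$.

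We can also pass in either direction between $f=f_0+x^mf_1$, stored with length
$2m$, and its two halves $f_0,f_1$, stored with length $m$. Indeed, $Z_{2m}$
consists of the two sets $e^{\pm i\pi/(2m)}Z_m$, on which the values of $f$ are
$V_{m,\pm\pi/2}F_m(f_0\mp if_1)$. These rotations and the roots of unity are
included in the precomputation.

A code for $a$ is a stored polynomial $f$ with $f(B)=a$ and $\|f\|\le7mB$. We
claim that any stored $f$ with $f(B)\equiv a\pmod{B^m+1}$ can be
\emph{normalized}, that is, converted into a code for $a$, in time
$O(mb\,\mu(n))$.

Let $y$ be an integer vector nearest to $E_mf/(mB)$, and let
$g=E_m^{\mathsf T}y$. This is an integer polynomial. By \eqref{eq:orth} its
stored form is $my$, so we do not have to compute its coefficients. The entries
of $E_m(f-Bg)$ are at most $mB/2$ in absolute value, whence $\|f-Bg\|\le mB/2$
and $\|g\|\le\|f\|/B+m/2$. The polynomial
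\[
f^*=(f-Bg)+xg\bmod(x^m+1)
\]
thus satisfies $f^*(B)\equiv a\pmod{B^m+1}$ and $\|f^*\|\le mB+\|f\|/B$. After
three such steps we may assume that $\|f\|\le2mB$.

Now $f(B)=a+c(B^m+1)$ for an integer $c$ with $|c|\le4m$. Every polynomial $f$
of degree less than $m$ satisfies
\begin{equation}\label{eq:top}
\left|\frac{f(B)}{B^m}-\frac{[x^{m-1}]f}{B}\right|\le\frac{2\|f\|}{B^2}.
\end{equation}
Hence $B^{-1}[x^{m-1}]f$ is within $1/8+8m/B<1/2$ of $c$, which determines $c$.
The polynomial $f-c-cBx^{m-1}$ is a code for $a$, and the claim follows.

The product of two codes modulo $x^m+1$ has norm at most
$\sqrt m(7mB)^2\le B^3$, so it can be normalized. The same holds for sums and
differences, and a power of two is represented by a monomial. This proves (i).
For (ii), we double the length by joining a zero upper half, and we halve it by
normalizing $f_0-f_1$.

For (iii), form a code $f_0+x^mf_1$ of length $2m$ for $2^{mb-k}a$. Then
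$a/2^k=f_1(B)+f_0(B)/B^m$. By \eqref{eq:top}, an integer $c'$ nearest to
$B^{-1}[x^{m-1}]f_0$ differs from $f_0(B)/B^m$ by less than $1$. It suffices to
normalize $f_1+c'$.

Finally, an ordinary FFT converts between $F_mf$ and the coefficients of $f$.
These can be obtained from the binary expansion of $a$, or added up to give it,
in time $O(mb)$.
\end{proof}

The following lemma is all that we need from this section. Its algorithm is the
accumulating remainder tree of Costa, Gerbicz and Harvey \cite{CGH}, in the
matrix form of Harvey \cite{Harvey}.

\begin{lemma}\label{lem:tree}
Let $A_1,\ldots,A_n$ be $2\times2$ integer matrices and $q_1,\ldots,q_n$
positive integers, all with $O(\log n)$ bits. In either model, the product
$A_1\cdots A_n$ and all the residues $A_1\cdots A_{i-1}\bmod q_i$ can be
computed in time $O(n\,\mu(n)\log^2n)$.
\end{lemma}
\begin{proof}
Pad the lists so that $n$ is a power of two, and place them at the leaves of a
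complete binary tree. Going up, compute at each node $v$ the products $A_v$ and
$q_v$ of the matrices and moduli below it. Going down, start with $C=I$ at the
root. If $v$ has left and right children $v'$ and $v''$, put
\[
C_{v'}=C_v\bmod q_{v'},\qquad C_{v''}=C_vA_{v'}\bmod q_{v''}.
\]
By induction, $C_v$ is congruent modulo $q_v$ to the product of all the
matrices to the left of $v$. At a node with $k$ leaves, all the integers have
$O(k\log n)$ bits. Ordinary arithmetic thus costs $O(M(n\log n))$ per level,
which proves the lemma for multitape machines.

With random access, we use codes of length $O(k)$ at such a node. In place of
$a\bmod q$, it suffices to find $a-cq$ for an integer $c$ with $|c-a/q|<2$. We
first compute all the $q_v$ in floating point with $O(b)$ bits. For each
$q=q_v$, this gives an integer $e$ with $t=q/2^e\in[1/4,1]$, and a $b$-bit
approximation $y$ to $1/t$.

If $|1-ty|\le2^{-l}$, then the Newton step $y\leftarrow y(2-ty)$, carried out
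with $2l+O(1)$ fractional bits, gives $|1-ty|\le2^{1-2l}$. Each truncation may
err by one unit in the last place, so only the operations of
Lemma~\ref{lem:code} are needed. The lengths increase geometrically. We
therefore obtain $1/t$ to $O(kb)$ bits, and then $c$ and $a-cq$, in time
$O(kb\,\mu(n))$.

Each level now costs $O(nb\,\mu(n))$. Conversions are needed only at the
leaves, at the root, and for the starting values $y$. The converted codes have
total length $O(n)$, so the conversions cost $O(nb\log b\log n)$. The results
at the leaves are finally reduced exactly, in binary.
\end{proof}

\section{Bounds for hypergeometric sums}\label{sec:sums}

From here on, all statements hold in both models. Fix positive integers $d$ and
$q$. We consider \eqref{eq:hyp} for large $T$, where $z=u/v$ with integers $u$
and $v\ne0$, no $\beta_i$ is zero or a negative integer, and
\begin{equation}\label{eq:height}
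\alpha_i,\beta_i\in q^{-1}\Z,\qquad|\alpha_i|,|\beta_i|\le2^hT,\qquad
|u|,|v|\le2^h,
\end{equation}
with $1\le h=O(\log T)$. The parameters may vary with $T$. Define
\[
P(j)=u\prod_{i=1}^dq^2(j+\alpha_i),\qquad Q(j)=v\prod_{i=1}^dq^2(j+\beta_i),
\]
which are polynomials with integer coefficients, and
\begin{equation}\label{eq:matrix}
A(j)=\begin{pmatrix}P(j)&Q(j)\\0&Q(j)\end{pmatrix},\qquad
A[a,a')=A(a)A(a+1)\cdots A(a'-1).
\end{equation}
The sum \eqref{eq:hyp} is the upper right entry of $A[0,T)$ divided by the
lower right entry.

The next lemma is a version of the cancellation studied in \cite[\S3]{CHTZZ},
with one explicit divisor for all blocks of a given length.

\begin{lemma}\label{lem:content}
Let $L\ge1$ and $0\le a\le T-L$ be integers, and put
$G=(L!/\operatorname{lcm}(1,\ldots,L))^d$. Then the entries of $A[a,a+L)/G$ are
integers with $O(L(h+\log(T/L)))$ bits.
\end{lemma}
\begin{proof}
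If $\alpha\in q^{-1}\Z$, then $k!$ divides $q^{2k}(\alpha)_k$. Indeed,
$q^k(\alpha)_k$ is a product of $k$ consecutive terms of an integer progression
with difference $q$. It therefore contains each prime $p\nmid q$ at least as
often as $k!$ does. The other factor $q^k$ takes care of the primes dividing
$q$.

Each entry of $A[a,a+L)$ is a sum of at most $L$ products of the form
\[
P(a)\cdots P(a+k-1)\,Q(a+k)\cdots Q(a+L-1),\qquad0\le k\le L.
\]
Such a product is divisible by $(k!\,(L-k)!)^d$. It is therefore divisible by
$G$, since $\binom Lk$ divides $\operatorname{lcm}(1,\ldots,L)$.

For $0\le j<T$, both $|P(j)|$ and $|Q(j)|$ are at most $2^{O(h)}T^d$. By
Chebyshev's estimate $\operatorname{lcm}(1,\ldots,L)=2^{O(L)}$, we have
$G\ge2^{-O(L)}L^{dL}$. This gives the bound on the size.
\end{proof}

\begin{lemma}\label{lem:sum}
Assume \eqref{eq:height}, and put $S=T(h+\log\log T)$. The sum \eqref{eq:hyp}
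can be computed exactly, as a quotient of integers with $O(S)$ bits, in time
$O(S\,\mu(T)\log T)$.
\end{lemma}
\begin{proof}
Let $L=\lfloor T/\lceil\log_2T\rceil^3\rfloor$ and $K=\lfloor T/L\rfloor$. By
Lemma~\ref{lem:content}, the matrices
\[
D_t=A[tL,tL+L)/G,\qquad0\le t<K,
\]
have integer entries of absolute value less than $2^W$, where $W\ge L$ is a
suitable constant multiple of $L(h+\log\log T)$. Thus $KW=O(S)$ and
$W=O(S/\log^3T)$. By Chebyshev's estimates, there is a constant multiple $Y$ of
$W$ such that the product $\Pi$ of the primes $p$ with $L<p\le Y$ exceeds
$2^{W+1}$. There are $\Theta(W/\log T)$ such primes, and none divides $G$.

We first list the primes up to $Y$, which takes time $O(Y\log^2Y\log\log Y)$
\cite[\S2]{CGH}. We then compute $G$, $\Pi$, the inverses
$(G\Pi/p)^{-1}\bmod p$, and the incomplete block $A[KL,T)$. Ordinary product
and remainder trees \cite{Bernstein} and Euclid's algorithm do all this in time
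$O(W\log^4T)=O(S\log T)$.

Next we find the residues of the blocks. There are $O(S/\log T)$ pairs $(t,p)$.
For each pair, write $tL\bmod p=cL-i$ with $0\le i<L$, so that
$0\le c\le\lceil Y/L\rceil$. Since $A(j+p)\equiv A(j)\pmod p$, we have
\begin{equation}\label{eq:fold}
A[tL,tL+L)\equiv A[cL-i,cL)\;A[cL,cL+L-i)\pmod p.
\end{equation}
Sort the pairs according to $c$ and $i$. For each $c$, form the list
\[
A(cL),\ A(cL+1),\ \ldots,\ A(cL+L-1),
\]
and give each of these matrices the modulus $1$. For each pair $(t,p)$ with
this value of $c$, insert an identity matrix with modulus $p$ after the first
$L-i$ of the original matrices. Lemma~\ref{lem:tree}, applied to this list,
gives the second factor in \eqref{eq:fold} for all these pairs at once. The
first factor is obtained in the same way from the transposes of
$A(cL-1),\ldots,A(cL-L)$, with the insertion after the first $i$ matrices.

Each list has length at least $L$, and its items have $O(\log T)=O(\log L)$
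bits, as Lemma~\ref{lem:tree} requires. The total length of the lists is
\[
O(Y+S/\log T)=O(S/\log T).
\]
The applications of Lemma~\ref{lem:tree} therefore cost $O(S\,\mu(T)\log T)$.
Merge sorting, before and after, and the arithmetic on individual items cost
$O(\log^2T)$ per item, which is $O(S\log T)$ in total.

To recover an entry of $D_t$, multiply the corresponding residue in
\eqref{eq:fold} by $(G\Pi/p)^{-1}$ modulo $p$, and call the result $y_p$. The
entry is the residue of $\sum_py_p\Pi/p$ modulo $\Pi$ with least absolute
value. Since
\[
\prod_p\begin{pmatrix}p&y_p\\0&p\end{pmatrix}
=\begin{pmatrix}\Pi&\sum_py_p\Pi/p\\0&\Pi\end{pmatrix},
\]
Lemma~\ref{lem:tree} and one division give it in time $O(W\mu(T)\log T)$. For
all $t$ together, this is $O(S\,\mu(T)\log T)$.

Finally, ordinary binary splitting gives
\[
D_0\cdots D_{K-1}\,A[KL,T)=G^{-K}A[0,T),
\]
whose entries have $O(S)$ bits. This costs $O(M(S)\log\log T)$, which is within
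the stated bound in both models. The right column is the required fraction.
\end{proof}

\section{Bounds for the approximation error}\label{sec:error}

Fix a rational number $x$ with $0<x\le1$. For positive integers $N$, put
\[
\phi_N(t)=\frac{\Gamma(N+x+t)}{\Gamma(N+x)\,N^t},
\]
and put $\phi_\infty(t)=1$. With $\psi=\Gamma'/\Gamma$, we have
\begin{equation}\label{eq:deriv}
\phi_N(0)=1,\qquad\phi_N'(0)=\psi(N+x)-\ln N.
\end{equation}
At integers $k\ge0$, the values $\phi_N(k)=(N+x)_k/N^k$ are rational. We use
them to approximate derivatives at zero. For $N\le N'\le\infty$ and integers
$s,T\ge1$, define
\begin{equation}\label{eq:Sigma}
\Sigma_s(T,N,N')=\sum_{k=1}^T\frac{(-1)^{k-1}}{k^s}\binom Tk
\frac{\phi_{N'}(k)}{\phi_N(k)},\qquad
w_T(t)=\prod_{k=1}^T\Bigl(1-\frac tk\Bigr)^{-1}.
\end{equation}
Binomial sums of the numbers $H_k-\ln k$ are known to approximate $\gamma$ at a
geometric rate \cite{HPHP}, but they involve many logarithms, whereas
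\eqref{eq:Sigma} involves none. We estimate it by a N\"orlund--Rice integral
\cite{FS}.

\begin{lemma}\label{lem:error}
If $16T\le N\le N'\le\infty$, then
\[
\left|[t^s]\,\frac{w_T(t)\phi_{N'}(t)}{\phi_N(t)}-\Sigma_s(T,N,N')\right|
\le\left(\frac{100\,T}{N}\right)^{T/2}.
\]
\end{lemma}
\begin{proof}
Let $R=\sqrt{NT}$, so that $4T\le R\le N/4$. On the disc $|t|\le R$, the
function $\phi_N$ is analytic and has no zeros. Since
$\psi(N)<\ln N<\psi(N+1)$, we have $|\phi_N'(0)|\le1/N$. Also,
\[
|(\ln\phi_N)''(t)|=\Bigl|\sum_{k\ge0}(N+x+t+k)^{-2}\Bigr|
\le\frac1{N-R-1}\le\frac2N.
\]
Hence
\begin{equation}\label{eq:flat}
|\ln\phi_N(t)|\le\frac{|t|+|t|^2}{N}\le T+\frac14\qquad(|t|\le R).
\end{equation}
The same bound holds for $\phi_{N'}$, so $\phi=\phi_{N'}/\phi_N$ satisfies
$|\phi|\le e^{2T+1/2}$ on the disc.

The function $t^{-s-1}w_T(t)\phi(t)$ has residue $[t^s](w_T\phi)$ at zero. At
$t=k$, for $1\le k\le T$, its residue is $(-1)^kk^{-s}\binom Tk\phi(k)$. The
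difference in the lemma is thus the sum of its residues in the disc. On $|t|=R$
we have $|w_T(t)|\le T!/(R-T)^T\le(4T/(3R))^T$. By the residue theorem, the
difference is at most
\[
R^{-s}e^{1/2}\left(\frac{4e^2T}{3R}\right)^T
\le\left(\frac{10\,T}{R}\right)^T=\left(\frac{100\,T}{N}\right)^{T/2}
\]
in absolute value.
\end{proof}

Putting $k=i+1$ in \eqref{eq:Sigma} gives, for finite $N'$,
\begin{equation}\label{eq:hypform}
\Sigma_s(T,N,N')=T\,\frac{\phi_{N'}(1)}{\phi_N(1)}\sum_{i=0}^{T-1}
\frac{(1-T)_i\,(1)_i^s\,(N'+x+1)_i}{(2)_i^{s+1}\,(N+x+1)_i}
\left(\frac N{N'}\right)^i.
\end{equation}
The sum on the right has the form \eqref{eq:hyp} with $d=s+2$. For $N'=\infty$,
the factor $(N'+x+1)_i/(N')^i$ is replaced by $1$.

\section{A complete complexity bound}\label{sec:complete}

Lemma~\ref{lem:sum} does not cover the case $N'=\infty$, so we use that case
only when $N$ is large enough for $O(n/\log n)$ terms to suffice. We reach such
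an $N$ in $O(\log\log n)$ steps, halving the number of terms each time. This
schedule is analogous to that of the bit-burst algorithm \cite{CC}.

\begin{theorem}\label{thm:main}
Let $n\ge4$ be a power of two, let $J=\lceil\log_2\log_2n\rceil$, and put
\[
T_j=2^{2-j}n,\quad N_j=2^{2^j+9}n\quad(0\le j\le J),\qquad N_{J+1}=\infty.
\]
Take $x=1$ in \eqref{eq:Sigma}, and let
\[
\widetilde\gamma=H_{N_0}-\ln N_0
+\sum_{j=0}^J\bigl(\Sigma_1(T_j,N_j,N_{j+1})-H_{T_j}\bigr).
\]
Then $|\widetilde\gamma-\gamma|\le(J+1)4^{-n}$, and $\widetilde\gamma$ can be
evaluated to within $4^{-n}$ in time \eqref{eq:new}.

Consequently, $n$ bits of $\gamma$ can be computed in time
\[
O(M(n)\log n\log\log n)
\]
on a multitape Turing machine, and in time
\[
O(n\log n\,(\log\log n)^3)
\]
with random access.
\end{theorem}
\begin{proof}
For $0\le j\le J$ we have $N_j\ge16T_j$ and $100T_j/N_j\le2^{-2^j}$, so
\begin{equation}\label{eq:steperror}
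(100\,T_j/N_j)^{T_j/2}\le4^{-n}.
\end{equation}
Since $w_T'(0)=H_T$, Lemma~\ref{lem:error} shows that the term of index $j$ in
$\widetilde\gamma$ is within $4^{-n}$ of $\phi_{N_{j+1}}'(0)-\phi_{N_j}'(0)$.
By \eqref{eq:deriv}, the sum of these differences is
\[
-\phi_{N_0}'(0)=\ln N_0-\psi(N_0+1)=\gamma-H_{N_0}+\ln N_0.
\]
This proves the error bound.

For $j<J$, we evaluate \eqref{eq:hypform} by Lemma~\ref{lem:sum}. Here
$N_j/N_{j+1}=2^{-2^j}$, and \eqref{eq:height} holds with $h=2^{j+1}+j+8$. This
is $O(\log T_j)$, because $2^j<\log_2n$ and $T_j\ge n/\log_2n$. The quantity
$S$ of that lemma is
\[
S_j=O(n+2^{-j}n\log\log n),\qquad\text{so that}\qquad
\sum_{j<J}S_j=O(n\log\log n).
\]
The total cost of these sums is therefore bounded by \eqref{eq:new}.

For $j=J$, the sum has $T_J=O(n/\log n)$ terms, and $N_J=O(n^3)$. The ratios of
consecutive terms are quotients $P(i)/Q(i)$ of integers with $O(\log n)$ bits.
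We form the matrices \eqref{eq:matrix} from these integers and multiply them
directly by Lemma~\ref{lem:tree}. This gives a fraction with $O(n)$ bits in
time $O(n\,\mu(n)\log n)$.

The remaining quantities are obtained from
\[
H_T=\sum_{k=0}^{T-1}\frac{(1)_k}{(2)_k},\qquad
\ln2=\frac12\sum_{k=0}^\infty\frac{(1)_k}{(2)_k}\,2^{-k},
\]
since $N_0=2^{10}n$ is a power of two. They require $O(n)$ terms in all, and
Lemma~\ref{lem:sum} applies with $h=1$.

Converting all the fractions to fixed point takes $O(J)$ divisions, whose
operands have $O(n\log\log n)$ bits in total. The cost $O(M(n\log\log n))$ is
within \eqref{eq:new} in both models. The last assertion follows from
\eqref{eq:mu}, on rounding the required precision up to a power of two.
\end{proof}

The same lemmas apply to the other constants mentioned in the introduction.

\begin{corollary}\label{cor:others}
Each of the following numbers can be computed to $n$ bits within the time
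bounds of Theorem~\ref{thm:main}, with implied constants depending on the
number:
\begin{enumerate}
\item[(i)] the sum
\[
\sum_{k=0}^\infty R(k)\,
\frac{(\alpha_1)_k\cdots(\alpha_d)_k}{(\beta_1)_k\cdots(\beta_d)_k}\,z^k,
\]
where $R$ is a polynomial with rational coefficients, the $\alpha_i$, $\beta_i$
and $z$ are rational, $\beta_i\notin\{0,-1,-2,\ldots\}$, and $|z|<1$;
\item[(ii)] $\Gamma(x)$, for rational $x>0$;
\item[(iii)] the Hurwitz zeta value $\zeta(s,x)$, for an integer $s\ge2$ and
rational $x\in(0,1]$; hence also $\zeta(s)$ and the Dirichlet $L$-values
$L(s,\chi)$, including Catalan's constant.
\end{enumerate}
\end{corollary}
\begin{proof}
For (i), write $R(k)$ as a linear combination of the polynomials
$\binom{k+l}{l}=(l+1)_k/(1)_k$. Truncate each resulting series after $O(n)$
terms, and apply Lemma~\ref{lem:sum} with $h=O(1)$.

For (ii), let $x=a/q$. In terms of the beta function,
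$\Gamma(x)^q=(a-1)!\prod_{j=1}^{q-1}\mathrm B(x,jx)$. Splitting the beta
integral at $1/2$ gives two integrals of the form \cite[8.17.8]{DLMF}
\[
\int_0^{1/2}t^{u-1}(1-t)^{v-1}dt
=\frac{2^{-u-v}}{u}\sum_{k=0}^\infty\frac{(u+v)_k}{(u+1)_k}\,2^{-k}.
\]
The series are covered by (i), and the roots cost $O(M(n))$.

For (iii), use the $T_j$ and $N_j$ of Theorem~\ref{thm:main} with the given $x$,
and put $g_j=w_{T_j}\phi_{N_{j+1}}/\phi_{N_j}$. The Taylor series of $\ln\Gamma$
gives
\begin{equation}\label{eq:hurwitz}
s\,[t^s]\ln g_j=\sum_{k=1}^{T_j}k^{-s}
+(-1)^s\bigl(\zeta(s,N_{j+1}+x)-\zeta(s,N_j+x)\bigr),
\end{equation}
where $\zeta(s,\infty)=0$. As $g_j(0)=1$, the left side is a fixed polynomial in
the coefficients $[t^l]g_j$, $1\le l\le s$. By Lemma~\ref{lem:error} and
\eqref{eq:steperror}, the sums $\Sigma_l(T_j,N_j,N_{j+1})$ approximate these
coefficients to within $4^{-n}$. We compute those sums as in the theorem.

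On $|t|=1/2$ we have $|w_T(t)|\le4^T/\binom{2T}{T}=O(\sqrt T)$. By
\eqref{eq:flat} and Cauchy's estimate, the coefficients $[t^l]g_j$ are thus
$O(\sqrt n)$, so we obtain the left side of \eqref{eq:hurwitz} with error
$n^{O(1)}4^{-n}$. Summing over $j$ determines $\zeta(s,N_0+x)$, and
\[
\zeta(s,x)=\zeta(s,N_0+x)+x^{-s}\sum_{k=0}^{N_0-1}\frac{(x)_k^s}{(x+1)_k^s}.
\]
This last sum and the power sums in \eqref{eq:hurwitz} have $O(n)$ terms in
all, and Lemma~\ref{lem:sum} applies to them with $h=1$. Finally, if $\chi$ has
period $q$, then $L(s,\chi)=q^{-s}\sum_{a=1}^q\chi(a)\zeta(s,a/q)$. The fixed
algebraic numbers $\chi(a)$ cost $O(M(n))$ by Newton's method.
\end{proof}

\begin{remark}
Since Lemma~\ref{lem:sum} is exact and allows the parameters to grow, it also
applies to integer sequences. For example, it gives the Ap\'ery number
\[
\sum_{k=0}^n\binom nk^2\binom{n+k}{k}^2
=\sum_{k=0}^n\frac{(-n)_k^2\,(n+1)_k^2}{(1)_k^4}
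\]
in time \eqref{eq:new}.
\end{remark}

\begin{remark}
A recent preprint \cite{OpenAI} gives $M(n)=O(n\log^{1-\kappa}n)$ on a
multitape machine with $\kappa=2^{-182}$, and an extension to every
$\kappa<1/2$ is quoted in \cite[(3.1)]{Dirichlet}. Our proofs use neither
result. Table~\ref{tab:bounds} compares \eqref{eq:old} and \eqref{eq:new} for
any admissible $\kappa$. The value $\kappa=0$ corresponds to \cite{HvdH}.
\end{remark}

\begin{remark}
The algorithm has not been implemented. Its implied constants are large, and we
do not claim that it is faster than binary splitting at any practical
precision. We also do not know whether the factor $\log\log n$ in
\eqref{eq:new} can be removed. It arises both from the size of the blocks in
Lemma~\ref{lem:sum} and from the number of steps in Theorem~\ref{thm:main}.
\end{remark}

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|l|l}
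Model&Binary splitting&Theorem~\ref{thm:main}\\
\hline
Multitape&$O(n\log^{3-\kappa}n)$&$O(n\log^{2-\kappa}n\,\log\log n)$\\
Random access&$O(n\log^{3-\kappa}n)$&$O(n\log n\,(\log\log n)^3)$
\end{tabular}
\caption{Time for $n$ bits of $\gamma$ when $M(n)=O(n\log^{1-\kappa}n)$.}
\label{tab:bounds}
\end{table}

\end{document}
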